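\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ew}{\operatorname{Ew}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\title{A Tight $\Theta(n\log(n/S))$ Time--Space Tradeoff\\ for a Decision Problem on General Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, the time needed to compute the second-lowest bit of the number of cycles of a read-only permutation of $n$ elements. With $S$ bits of workspace it is $\Theta(n\log(2n/S))$, for every $S$ from $O(\log n)$ to $n$. The upper bound is deterministic. The lower bound holds for unrestricted randomized branching programs with two-sided error $1/3$, even if they may also query the inverse permutation. To our knowledge this is the first tight superlinear time--space tradeoff for a decision problem in a general sequential model. The same lower bound follows for counting the connected components of a graph given by adjacency lists.

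Beame, Liew and P\u{a}tra\c{s}cu [ICALP 2015] pointed out that the known methods for decision problems in this model also apply to nondeterministic programs for the function or its complement. Our problem and its complement both have nondeterministic programs of linear time and logarithmic space, so our proof overcomes this barrier. We show that, under the Ewens distribution, a decision tree that leaves many entries unread sees no long stretch of most cycles. This lets us partition the inputs into rectangles of a two-player game on the unread entries. We refute the game with an XOR lemma and a commutator argument.
\end{abstract}

\section{Introduction}

How much time does a computation lose when it can reread its input but has little room to write? The standard setting for this question is the branching program~\cite{BC82}. Time $T$ counts accesses to the $n$ input words, space $S$ counts the bits remembered between accesses, and everything else is free. A lower bound in this model holds for every random-access machine with read-only input.

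For problems with many outputs, tight answers have been known for decades. Sorting has $TS=\Theta(n^2)$ over almost the whole range of $S$~\cite{BC82,Bea91,PR98}, and there are similar results for algebraic problems~\cite{Abr91}. Decision problems are far less well understood. Superlinear lower bounds came with the work of Beame, Jayram and Saks~\cite{BJS01} and Ajtai~\cite{Ajt02,Ajt05}, and were strengthened in~\cite{BSSV03,BV02}. None of these bounds is known to be matched by an algorithm. For element distinctness, for example, the lower bound of~\cite{BSSV03} is
\[
\Omega\Bigl(n\sqrt{\log(n/S)/\log\log(n/S)}\Bigr),
\]
while the algorithm of~\cite{BCM13} takes time $\widetilde O(n^{3/2}/\sqrt S)$.

The methods also have a qualitative limitation. As Beame, Liew and P\u{a}tra\c{s}cu~\cite{BLP15} explain, they apply equally to nondeterministic programs for the function or its complement. They therefore say nothing about a problem whose answer is hard to find but easy to verify. The analogue of $\mathsf{P}\neq\mathsf{NP}\cap\mathsf{coNP}$ was proved for read-once programs in~\cite{JRSW99} and for short oblivious programs in~\cite{BLP15}. The latter paper notes that going further, even to read-twice programs, requires new techniques.

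In this paper we give a natural decision problem whose tradeoff can be determined up to a constant factor, and which lies beyond this limitation.

\subsection{Our Contribution}

Let $\cyc(\pi)$ denote the number of cycles of a permutation $\pi$.

\begin{problem}[\textsc{CycleBit}]
Given query access to a permutation $\pi$ of $[n]$ and to $\pi^{-1}$, decide whether $\cyc(\pi)\bmod 4\in\{2,3\}$. Equivalently, output $f(\pi):=(-1)^{\lfloor \cyc(\pi)/2\rfloor}$.
\end{problem}

\begin{theorem}\label{thm:main}
There are constants $c_0,C_0>0$ such that the following hold for all sufficiently large $n$.
\begin{enumerate}
\item[(a)] For $1\le S\le n$, every randomized branching program of space $S$ that solves \textsc{CycleBit} with error at most $1/3$ has time
\[
T\ \ge\ c_0\, n\log(2n/S).
\]
\item[(b)] For $C_0\log n\le S\le n$, some deterministic branching program of space $S$ and time $C_0\,n\log(2n/S)$ computes $\cyc(\pi)$ exactly.
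\end{enumerate}
\end{theorem}

Part (a) is our main result and is proved in Section~\ref{sec:main}. Part (b) is a routine adaptation of an algorithm of Fich, Munro and Poblete~\cite{FMP95}, and is proved in Appendix~\ref{app:upper}. If inverse queries are forbidden, the randomized complexity is still $\Theta(n\log(2n/S))$.

\paragraph{Finding versus Verifying}
A nondeterministic program can guess the least element of every cycle and verify the count with $n$ queries. This yields the following separation for ordinary $n$-way branching programs, also proved in Appendix~\ref{app:upper}.

\begin{corollary}\label{cor:sep}
There is a total function $F:[n]^n\to\{0,1\}$, computable in logarithmic space, such that both $F$ and $1-F$ have nondeterministic branching programs of time $n$ and size $n^{O(1)}$, while every bounded-error randomized branching program for $F$ of time $O(n)$ has size $2^{\Omega(n)}$. With time $o(n\log n)$ it still has size $2^{n^{1-o(1)}}$.
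\end{corollary}

\subsection{Applications}

Cycle counting is a special case of several basic problems. Graphs are given by read-only adjacency lists.

\begin{problem}[Connected Components]\label{prob:cc}
Count the connected components of a simple $2$-regular undirected graph on $n$ vertices.
\end{problem}

\begin{problem}[Sorting by Swaps]\label{prob:swap}
Given an array containing each of $1,\dots,n$ once, find the least number of swaps that sorts it.
\end{problem}

\begin{problem}[Spanning Tree Weight]\label{prob:mst}
Find the weight of a minimum spanning tree of a connected $n$-vertex graph with maximum degree $4$ and edge weights in $\{1,2\}$.
\end{problem}

\begin{corollary}
With space $S\le n$ and error $1/3$, each of Problems~\ref{prob:cc}, \ref{prob:swap} and~\ref{prob:mst} requires time $\Omega(n\log(2n/S))$.
\end{corollary}

\begin{proof}
Sorting $\pi$ takes exactly $n-\cyc(\pi)$ swaps. For the graph problems, put a path $(v,0),(v,1),(v,2),(\pi(v),0)$ on the vertex set $[n]\times\{0,1,2\}$ for every $v$. The graph is simple and $2$-regular, it has $\cyc(\pi)$ components, and each adjacency query costs at most one query to $\pi$ or $\pi^{-1}$. Give its edges weight $1$, and add edges of weight $2$ between $(v,1)$ and $(v+1,1)$ for $v<n$. A minimum spanning tree then has weight $3n+\cyc(\pi)-2$. Subdividing one fixed edge handles vertex counts not divisible by $3$.
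\end{proof}

\subsection{Previous Works}

\subsubsection{Tradeoffs for Decision Problems}

\paragraph{Embedded Rectangles}
The bounds of~\cite{BJS01,Ajt02,Ajt05,BSSV03} share a framework that goes back to Borodin, Razborov and Smolensky~\cite{BRS93}. The computation is cut into time windows, the states between windows are fixed, and the windows are divided between two players. If $T=kn$, a random division leaves a $2^{-O(k)}$ fraction of the variables private to each player. Fixing the other variables gives a large rectangle on which the program is constant. One then chooses a function with no large monochromatic rectangle of this kind. This gives bounds of order $n\log(n/S)$ for quadratic forms over large fields~\cite{BSSV03}. A multiparty version reaches $n\log^2 n$ over much larger domains~\cite{BV02}. We use the windows and their random division in the same way.

\paragraph{Other Models}
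Tight or nearly tight tradeoffs for single-output problems are known for oblivious programs~\cite{AM88,BLP15} and comparison-based programs~\cite{Cha10}. Aryanfard et al.~\cite{AHK26} recently proved tradeoffs for \emph{dynamic} connectivity with a read-only graph, in part by bounding how many cycles a few probes can close. Their algorithms must answer after every update, so the problem has many outputs.

\subsubsection{Previous Work on Cycles of Permutations}

Finding the cycles of a read-only permutation was studied by Knuth~\cite{Knu71}, who analyzed an algorithm with average time $O(n\log n)$. Fich, Munro and Poblete~\cite{FMP95} achieved this time in the worst case with $O(\log^2 n)$ bits, or with $O(\log n)$ bits when $\pi^{-1}$ is available; see also~\cite{DGP21}. Theorem~\ref{thm:main} shows that these algorithms count cycles in optimal time, even compared with randomized algorithms that have $n^{0.99}$ bits.

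Lower bounds for counting cycles are known in streaming models~\cite{VY11,AS23}, where the algorithm cannot follow pointers. Products of permutations held by two players were studied by Raz and Spieker~\cite{RS95} and, in interleaved form, by Gowers and Viola~\cite{GV19}. Our game contains such an interleaved product, but we need a different kind of bound for it.

\subsection{Technical Contribution: The Rewiring Game}

\subsubsection{The Core Challenge}

Large rectangles alone cannot prove Theorem~\ref{thm:main}, because the linear-time nondeterministic program has them too. In that program almost every cycle is traversed within one window, so the two players' private entries hardly ever share a cycle. We must show that a program which cannot guess is unable to arrange this.

Two-sided error creates a second difficulty. The private entries depend on the input, and naming them reveals many bits per entry. After this information is revealed, we can only show that the players err with some inverse polynomial probability. That does not yet contradict error $1/3$.

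\subsubsection{Our Key Insight}

We draw $\pi$ with probability proportional to $\theta^{\cyc(\pi)}$, where $\theta=n/K$ and $K$ is a small power of $n/S$. Such a permutation has about $\theta\ln K$ cycles. When $M$ entries remain unread, the next new entry closes a cycle with probability exactly $\theta/(\theta+M-1)$, \emph{whichever entry is chosen}. A player who leaves $2^{-O(k)}n$ entries unread therefore closes only $O(k\theta)$ cycles. We prove the same bound for the number of cycles of which the player reads a contiguous eighth. For $k\ll\ln K$, many cycles thus carry private entries in the alternating order Alice, Bob, Alice, Bob.

On such cycles Alice can permute the stretches between her two entries without changing the count, and so can Bob. If both do so, their moves interact through a commutator. When the moves overlap in exactly one cycle, three cycles merge into one and $f$ changes sign.

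\paragraph{Verification and Abstention}
We choose the private entries by a rule that the other player can verify from his or her own input. This produces a \emph{partition} of the inputs into rectangles, which preserves the error probability. We then write $f$ as a product of many block signs and pass to one block. There the players either abstain openly or answer with polynomially small error. Verifying a simulation and abstaining on a detected failure is the device Ko~\cite{Ko26} used for Boolean cell-probe bounds. The error reduction is a variant of the XOR lemmas for information complexity of Sawettamalya and Yu~\cite{SY25} and Sherstov~\cite{She26}, which build on~\cite{BJKS04,BBCR10,Yu22}. Our partition need not come from a protocol, so we give a direct proof.

\subsubsection{The Complete Argument}

\begin{enumerate}
\item \textbf{Simulation (Section~\ref{sec:sim}).} A program that is too fast yields a solution of a two-player \emph{Rewiring Game}.
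\item \textbf{Game lower bound (Section~\ref{sec:game}).} The game has no solution.
\end{enumerate}
The two parts meet only in Definition~\ref{def:solution}.

\subsection{What Remains Open?}

The new features of Theorem~\ref{thm:main} are that it is tight and that it applies to a problem which is easy to verify. It does not increase the largest known time lower bound for an explicit function. As for element distinctness, $n$ counts input words of $\log n$ bits. Our moves preserve the sign of the permutation, so the proof says nothing about the lowest bit of $\cyc(\pi)$. It also leaves open the general tradeoff for the median, the problem studied in~\cite{BLP15}.

\section{Preliminaries}

We write $\log$ for the binary logarithm and $\ln$ for the natural one. An \emph{arc} of $\pi$ is a pair $v\to\pi(v)$, with \emph{tail} $v$ and \emph{head} $\pi(v)$.

\subsection{Branching Programs}

A branching program is a directed acyclic graph with one source. Each internal node is labeled by a query $\pi(v)$ or $\pi^{-1}(v)$ and has one outgoing edge for each answer. Each sink is labeled by an output. The program has \emph{time} $T$ if every path has at most $T$ edges, and \emph{space} $S$ if it has at most $2^S$ nodes. A query of either kind reveals one arc, and we say that it \emph{reads} this arc.

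A randomized program is a distribution over programs obeying the same bounds, so random bits cost no space. Correctness is required only on permutations.

\subsection{Information Theory}

We write $H$ for entropy and $D(P\|Q)=\sum_\omega P(\omega)\log\frac{P(\omega)}{Q(\omega)}$ for divergence. We use the chain rule, subadditivity, and the fact that conditioning does not increase entropy. The chain rule for divergence gives the following.

\begin{fact}\label{fact:chain}
For every partition of the sample space into parts $O$,
\[
D(P\|Q)\ \ge\ \sum_O P(O)\,D\bigl(P(\cdot\mid O)\,\|\,Q(\cdot\mid O)\bigr).
\]
\end{fact}

\subsection{The Ewens Distribution}

For real $\theta\ge1$, the Ewens distribution $\Ew(n,\theta)$~\cite{Ewe72} gives a permutation of $[n]$ the probability
\[
\frac{\theta^{\cyc(\pi)}}{\theta(\theta+1)\cdots(\theta+n-1)}.
\]
The following facts are standard. A proof is in Appendix~\ref{app:omitted}.

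\begin{fact}\label{fact:ewens}
\leavevmode
\begin{enumerate}
\item[(a)] Any $n-M$ arcs with distinct tails and distinct heads split $[n]$ into closed cycles and $M$ paths, where a single vertex counts as a path. Given that $\pi\sim\Ew(n,\theta)$ contains these arcs, the permutation it induces on the paths has law $\Ew(M,\theta)$.
\item[(b)] Under $\Ew(M,\theta)$, any $s$ given disjoint cycles covering $\nu$ points all occur with probability $\theta^s/\prod_{j=1}^{\nu}(\theta+M-j)$.
\item[(c)] Under $\Ew(n,\theta)$, the expected number of cycles of length $l$ is at most $\theta/l$. It is at least $e^{-2}\theta/l$ when $l\le\min\{n/2,\,n/\theta\}$. The expected number of ordered pairs of distinct cycles of lengths $l$ and $l'$ is at most $\theta^2/(ll')$.
\end{enumerate}
\end{fact}

\section{Main Proof}\label{sec:main}

We now prove the lower bound.

\medskip\noindent\textbf{Theorem~\ref{thm:main}(a).} \emph{For $1\le S\le n$, every randomized branching program of space $S$ that solves \textsc{CycleBit} with error at most $1/3$ has time $\Omega(n\log(2n/S))$.}

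\paragraph{Parameters}
We make no attempt to optimize constants. Put $\gamma:=2^{-37}$, $\beta:=256/\gamma$ and $\eps:=\gamma^2/512$. Define
\[
K:=\bigl\lfloor (n/S)^{1/(25\beta)}\bigr\rfloor,\qquad
k:=\lfloor 10^{-4}\ln K\rfloor,\qquad
\theta:=\frac nK,\qquad
m:=\Bigl\lfloor\frac{\theta}{K^\beta}\Bigr\rfloor,\qquad
t:=\frac\theta m .
\]
Until the last paragraph of this section, we assume that $K$ exceeds a sufficiently large absolute constant. Since $n\ge SK^{25\beta}$, we have $m\ge K^{24\beta-1}/2$. Hence
\begin{equation}\label{eq:params}
K^\beta\le t\le 2K^\beta\qquad\text{and}\qquad m>t^{20}.
\end{equation}

\paragraph{Blocks}
Suppose that some vertices carry a \emph{mark} of type $1$, $2$, $3$ or $4$. A cycle has $j$ \emph{laps} if its marks, read around the cycle from a suitable point, spell $1234$ exactly $j$ times. It is \emph{regular} if it has one lap or three laps. A \emph{segment} of such a cycle is the sequence of arcs from one mark to the next, and its type is the type of its first mark. Segments of types $1$ and $3$ belong to Alice, and those of types $2$ and $4$ belong to Bob.

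A \emph{block} is obtained from a permutation of a possibly empty marked vertex set, all of whose cycles are regular, by deleting at most one arc from each segment. The remaining arcs are \emph{public}. A deleted arc leaves an \emph{open tail} and an \emph{open head}, which have the type of its segment.

A \emph{completion} $\omega=(x,y)$ of the block joins the open tails of each type bijectively to the open heads of that type. The added arcs are called \emph{cuts}. Alice's input $x$ consists of the cuts of types $1,3$, and Bob's input $y$ of the cuts of types $2,4$. In every completion the marks follow one another in the order $1,2,3,4$, and each segment contains at most one cut. We use the following notation.
\begin{itemize}
\item $N$ is the number of marks of type $1$ in the block.
\item The \emph{weight} $\kappa(\omega)$ is $t^{\cyc(\omega)}$ if all cycles of $\omega$ are regular, and $0$ otherwise. The distribution proportional to $\kappa$ is denoted by $\mu$.
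\item $\chi(\omega)$ is $(-1)^j$, where $j$ is the number of cycles of $\omega$ with three laps.
\item A cycle is \emph{useful} if it has one lap and four cuts. We name it by its mark of type $1$, and $U(\omega)$ is the set of these names.
\end{itemize}

\paragraph{The Rewiring Game}
The players hold completions of $m$ blocks and wish to learn the product of the signs $\chi$ while revealing little.

\begin{definition}\label{def:solution}
A \emph{solution} is a finite random triple $(Z,X,Y)$ with the following properties. The variable $Z$ determines $m$ blocks, and $(X_i,Y_i)$ is a completion of block $i$. We write $N_i,\kappa_i,\mu_i,\chi_i,U_i$ for the objects attached to this block and completion, and $P_Z$ for the law of $(X,Y)$ given $Z$.
\begin{enumerate}
\item[(P1)] \emph{Rectangles.} For each value $z$ there are nonnegative functions $a_z,b_z$ such that
\[
P_z(x,y)=a_z(x)\,b_z(y)\prod_{i=1}^m\kappa_i(x_i,y_i).
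\]
\item[(P2)] \emph{Small information.} $\E\,D(P_Z\,\|\,\mu_1\times\dots\times\mu_m)\le 5mt\log K$.
\item[(P3)] \emph{Large advantage.} $\E\,\bigl|\E[\chi_1\cdots\chi_m\mid Z]\bigr|\ge 1-2\eps$.
\item[(P4)] \emph{Many useful cycles.} For each $i$, $\ \E N_i\le t$, $\ \E N_i^2\le 2t^2$ and $\E|U_i|\ge\gamma t$.
\end{enumerate}
\end{definition}

\subsection{Simulation Theorem}\label{sec:sim}

\begin{theorem}[Simulation]\label{thm:sim}
Suppose that a deterministic branching program of space $S$ and time $kn$ computes $f$ with error at most $\eps$ under $\Ew(n,\theta)$. Then the Rewiring Game has a solution.
\end{theorem}

Fix such a program and draw $\pi\sim\Ew(n,\theta)$. Divide time into $r:=\lceil kn/w\rceil\le K^3$ \emph{windows} of $w:=\lfloor n/K^2\rfloor$ steps. The \emph{trace} of $\pi$ is the sequence $\tau(\pi)=(v_1,\dots,v_r)$ of nodes reached at the ends of the windows, where a halted computation stays at its sink. There are at most $2^{rS}$ traces, and the trace determines the output.

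Let $v_0$ be the source. For any sequence $\tau=(v_1,\dots,v_r)$ of nodes, let $\cT_j^\tau$ be the decision tree that runs the program for $w$ steps from $v_{j-1}$. Then $\tau(\pi)=\tau$ if and only if every $\cT_j^\tau$ ends at $v_j$ on input $\pi$.

Assign each window to Alice or Bob by a fair coin, independently of each other and of $\pi$. A player \emph{reads} an arc if one of that player's windows reads it. The next claim is a second-moment estimate of the kind used in~\cite{BJS01,BSSV03}. It is proved in Appendix~\ref{app:omitted}.

\begin{claim}\label{cl:unread}
For every $\pi$, with probability at least $1-1/(2K)$ over the assignment, each player leaves at least $n/4^{k+1}$ arcs unread.
\end{claim}

\subsubsection{Few Cycles Are Exposed}

A set of arcs \emph{exposes} a cycle $C$ if $|C|\le K$ and the set contains at least $|C|/8$ consecutive arcs of $C$. The following lemma has no analogue for nondeterministic programs.

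\begin{lemma}\label{lem:expose}
Let $1\le M\le n$, and let $\cT$ be a decision tree that always reads at most $n-M$ distinct arcs. Put $\lambda:=8\theta(1+\ln(n/M))$ and $s:=\lfloor\theta/K\rfloor$. Then the arcs read by $\cT$ expose at least $6\lambda$ cycles with probability at most $2^{1-s}$.
\end{lemma}

\begin{proof}
By adding queries we may assume that $\cT$ reads exactly $n-M$ distinct arcs. Let $R_0$ count the cycles that it reads completely, and let $R_1$ count the other exposed cycles. Write $(R)_s=R(R-1)\cdots(R-s+1)$. We show that
\begin{equation}\label{eq:moments}
\E (R_0)_s\le\lambda^s\qquad\text{and}\qquad \E(R_1)_s\le\lambda^s .
\end{equation}
Since $s\le\lambda$, the inequality $R\ge3\lambda$ implies $(R)_s\ge(2\lambda)^s$. So the lemma follows from \eqref{eq:moments} by Markov's inequality.

\emph{Step 1: cycles read completely.} Suppose that $j$ arcs are still unread. A query for a new arc asks for the successor or predecessor of one of the $j$ known paths. It closes a cycle exactly when that path is a fixed point of the induced permutation. By Fact~\ref{fact:ewens}(a,b), this has probability $\theta/(\theta+j-1)\le\theta/j$, whatever the history. Hence $R_0$ is a sum of independent indicators, and $\E R_0\le\theta\ln(n/M)$. It follows that $\E(R_0)_s\le(\E R_0)^s\le\lambda^s$.

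\emph{Step 2: the other exposed cycles.} Condition on a leaf of $\cT$. Let its paths have $1\le d_1\le\dots\le d_M$ vertices, so that $\sum_i d_i\le n$. A \emph{candidate} is a cyclic sequence of distinct paths with at most $K$ vertices in total, whose longest path contains at least an eighth of these vertices. Every cycle counted by $R_1$ is a candidate.

Let $\nu(C)\le K$ be the number of paths in a candidate $C$. Any $s$ disjoint candidates use at most $sK\le\theta$ paths, so every factor in the denominator of Fact~\ref{fact:ewens}(b) is at least $M$. Therefore, conditionally on the leaf,
\[
\E(R_1)_s\le(\theta\Lambda)^s,\qquad\text{where}\quad \Lambda:=\sum_{\text{candidates }C}M^{-\nu(C)} .
\]

\emph{Step 3: bounding $\Lambda$.} List each candidate starting from one of its longest paths, say path $i$. Its other paths have at most $d_i$ vertices each and at most $7d_i$ in total. Let $\xi^i_1,\xi^i_2,\dots$ be independent copies of $\min\{d_i,d_{i'}\}$, where $i'$ is uniform in $[M]$. Then
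\[
\Lambda\ \le\ \frac1M\sum_{i=1}^M\ \sum_{j\ge0}\Pr\bigl[\xi^i_1+\dots+\xi^i_j\le 7d_i\bigr].
\]
The inner sum is the expected first time at which the partial sum exceeds $7d_i$. At that time the partial sum is at most $8d_i$. By Wald's identity, the inner sum is at most $8d_i/\E\xi^i_1$.

Put $\Sigma_i:=d_1+\dots+d_i$. We have $M\,\E\xi_1^i=\sum_{i'}\min\{d_i,d_{i'}\}\ge\max\{M,\Sigma_i\}$. Thus
\[
\Lambda\ \le\ 8\sum_{i=1}^M\frac{\Sigma_i-\Sigma_{i-1}}{\max\{M,\Sigma_i\}}
\ \le\ 8\int_0^n\frac{du}{\max\{M,u\}}
\ =\ 8\Bigl(1+\ln\frac nM\Bigr).
\]
So $\theta\Lambda\le\lambda$, which proves \eqref{eq:moments}.
\end{proof}

Call a cycle \emph{hidden} if its length lies in $[32,K]$ and it is exposed neither by the arcs Alice reads nor by the arcs Bob reads.

\begin{lemma}\label{lem:hidden}
For some $\ell\ge32$, the expected number of hidden cycles with length in $[\ell,2\ell)$ is at least $\theta/20$.
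\end{lemma}

\begin{proof}
Let $M:=\lceil n/4^{k+1}\rceil$ and fix the assignment of windows. For each player and each sequence $\tau$, consider the tree that runs that player's trees $\cT_j^\tau$ one after another and stops once it has read $n-M$ distinct arcs. Apply Lemma~\ref{lem:expose} to all of these trees. Here $s=\lfloor n/K^2\rfloor$ and $rS\le K^3S$. So, except with probability $2^{rS+2-s}\le1/(2K)$, each of the trees exposes fewer than $6\lambda$ cycles.

Now take $\tau=\tau(\pi)$. If a player leaves at least $M$ arcs unread, the corresponding tree reads exactly the arcs that the player reads. By Claim~\ref{cl:unread}, with probability at least $1-1/K$ the number of cycles exposed by either player is at most
\[
12\lambda\ \le\ 96\,\theta\bigl(1+(k+1)\ln4\bigr)\ \le\ 400k\theta\ \le\ 0.04\,\theta\ln K .
\]
The exceptional event adds at most $n/K=\theta$ to the expectation. By Fact~\ref{fact:ewens}(c), the expected number of cycles with length in $[32,K]$ is at least $e^{-2}\theta\ln(K/32)$. Since $e^{-2}>0.135$, the expected number of hidden cycles is at least $0.09\,\theta\ln K$. Their lengths fall into at most $\log K\le1.45\ln K$ dyadic intervals, and one of these intervals suffices.
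\end{proof}

\subsubsection{Constructing the Solution}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Fix $\ell$ as in Lemma~\ref{lem:hidden} and perform the following experiment.
\begin{enumerate}
\item Independently of everything so far, mark each vertex with probability $1/\ell$, and give each mark a uniform type in $\{1,2,3,4\}$.
\item Give each regular cycle an independent uniform label in $[m]$. Let $V_i$ be the set of vertices on cycles labeled $i$, and let $V_0$ contain the other vertices. The \emph{frame} $\Phi$ consists of the assignment of windows, the marks with their types, the sets $V_0,\dots,V_m$, and $\pi|_{V_0}$.
\item In each segment of a regular cycle, find the first arc that is not read by the player who does \emph{not} own the segment. If it exists and is among the first $K$ arcs of the segment, make it a cut. Let $o(v)\in[K]\cup\{\perp\}$ be the position of the cut in the segment starting at the mark $v$, where $\perp$ means that there is no cut.
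\item Let $Z$ consist of $\Phi$, $\tau(\pi)$, $o$, and all arcs of $\pi$ other than the cuts. Block $i$ is $\pi|_{V_i}$ with its cuts deleted, and $(X_i,Y_i)$ is the completion given by $\pi$.
\end{enumerate}
Each regular cycle contributes a factor $\theta/m=t$ to the probability of an outcome. So, given $\Phi$, the restrictions $\pi|_{V_i}$ are independent. Each has probability proportional to $t^{\cyc}$ among the permutations of $V_i$ whose cycles are all regular.

For a value $z$ of $Z$, let $\Omega_z$ be the set of permutations obtained by choosing a completion of positive weight in every block. Conditioning on the frame of $z$ and on $\pi\in\Omega_z$ gives exactly the law $\mu_1\times\dots\times\mu_m$. The law $P_z$ is obtained by conditioning further on $Z=z$.

\emph{Property (P1).} Let $z$ have trace $\tau$ and positions $o$. In any permutation in $\Omega_z$, the non-public arcs are exactly the arcs at the positions $o$, since all earlier arcs of their segments are public. So such a permutation gives $Z=z$ if and only if it has trace $\tau$ and Step~3 produces $o$. This happens if and only if it passes the following test for Alice and the symmetric test for Bob.
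\begin{itemize}
\item Alice's trees $\cT_j^\tau$ read no non-public arc of Bob's segments.
\item Each of her trees $\cT_j^\tau$ ends at $v_j$.
\item In each of Bob's segments, her trees together read every arc before position $o(v)$. If $o(v)={\perp}$, they read every arc of the segment at a position at most $K$.
\end{itemize}
Alice can perform her test from $z$ and $x$ alone. She runs her trees and rejects if one of them asks for the successor of one of Bob's open tails or the predecessor of one of his open heads. Otherwise she knows every answer. The arcs in the third condition are determined by $z$. Hence the indicator of $Z=z$ on $\Omega_z$ is a function of $x$ times a function of $y$, which proves (P1).

\emph{Property (P2).} Fix the frame, and take probabilities conditionally on it. Then
\[
D(P_z\,\|\,\mu_1\times\dots\times\mu_m)=\log\frac{\Pr[\pi\in\Omega_z]}{\Pr[Z=z]}.
\]
A permutation in $\Omega_z$ and the positions $o$ together determine the public arcs of $z$. So distinct values $z$ with the same pair $(\tau,o)$ have disjoint sets $\Omega_z$. By Jensen's inequality, the average divergence is at most
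\[
\log\sum_z\Pr[\pi\in\Omega_z]\ \le\ \log\#\{(\tau,o)\}\ \le\ rS+4\sum_{i=1}^mN_i\log(K+1).
\]
Now average over the frame. We have $rS\le\theta=mt$, and we show below that $\E N_i\le t$. This gives (P2).

\emph{Property (P3).} If $j$ regular cycles have three laps, then $\cyc(\pi)=\cyc(\pi|_{V_0})+\sum_iN_i-2j$. Hence $f(\pi)$ equals $\chi_1\cdots\chi_m$ times a sign determined by the frame. The output of the program is determined by $Z$ and equals $f(\pi)$ with probability at least $1-\eps$. This gives (P3).

\emph{Property (P4).} With $\rho=1/\ell$, every $j\ge1$ satisfies
\[
\sum_{l\ge j}\frac1l\binom lj\rho^j(1-\rho)^{l-j}=\frac1j\sum_{l\ge j}\binom{l-1}{j-1}\rho^j(1-\rho)^{l-j}=\frac1j .
\]
A regular cycle has $4$ or $12$ marks, and $\frac14+\frac1{12}=\frac13$. By Fact~\ref{fact:ewens}(c), the number of cycles labeled $i$ has mean at most $t/3$ and second factorial moment at most $t^2/9$. Each has at most three laps. So $\E N_i\le t$ and $\E N_i^2\le t^2+3t\le2t^2$.

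Finally, consider a hidden cycle of length $l\in[\ell,2\ell)$. Choose four stretches of $\lfloor l/16\rfloor$ vertices on it, separated by gaps of at least $l/8$ vertices. Suppose that the $u$th stretch contains one mark, of type $u$, for $u=1,\dots,4$, and that the cycle has no other marks. This has probability at least
\[
\Bigl(\frac{\lfloor l/16\rfloor}{4\ell}\Bigr)^4\Bigl(1-\frac1\ell\Bigr)^{2\ell}\ \ge\ 128^{-4}\cdot\frac1{16}\ =\ 2^{-32}.
\]
Each segment then has between $l/8$ and $K$ arcs. Since the cycle is hidden, neither player reads a whole segment. So all four segments are cut, and the cycle is useful. Lemma~\ref{lem:hidden} gives $\E|U_i|\ge2^{-32}\theta/(20m)\ge\gamma t$.
\end{proof}

\subsection{Rewiring Game Lower Bound}\label{sec:game}

\begin{theorem}\label{thm:game}
The Rewiring Game has no solution.
\end{theorem}

Suppose that $(Z,X,Y)$ is a solution. We first extract a guess for one block that is wrong with probability at most $1/m$. We then show that it must be wrong more often.

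\subsubsection{Small Error on One Block}

Let $I$ be uniform in $[m]$ and independent of $(Z,X,Y)$. Write $\omega:=(X_I,Y_I)$, and let $N,\kappa,\mu,\chi$ without subscripts refer to block $I$.

\begin{lemma}\label{lem:xor}
There is a random variable $W$, which determines $Z$, $I$ and a guess $\sigma\in\{-1,0,1\}$, with the following properties. Here $Q$ denotes the law of $\omega$ given $W$.
\begin{enumerate}
\item[(a)] For each value of $W$ there are nonnegative functions $a,b$ with $Q(x,y)=a(x)b(y)\kappa(x,y)$.
\item[(b)] $\Pr[\sigma=0]\le8\eps$ and $\Pr[\sigma=-\chi(\omega)]\le1/m$.
\item[(c)] $\E\,D\bigl(Q(\cdot\mid Y_I)\,\|\,\mu(\cdot\mid Y_I)\bigr)\le6t\log K$, and the same holds with $X_I$ in place of $Y_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le i\le m$ define
\[
L_i:=\E[\chi_1\cdots\chi_i\mid Z,X,Y_{>i}] .
\]
By (P1), the variables $Y_{\le i}$ and $X_{>i}$ are independent given $(Z,X_{\le i},Y_{>i})$. Hence $L_i$ is a function of $(Z,X_{\le i},Y_{>i})$.

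The sign $\chi_i$ is determined by $(Z,X,Y_{\ge i})$, so the tower rule gives
\[
L_i=\E[\chi_iL_{i-1}\mid Z,X,Y_{>i}].
\]
Consequently $\E(L_i-\chi_iL_{i-1})^2=\E L_{i-1}^2-\E L_i^2$. Since $L_0=1$, summing over $i$ yields
\begin{equation}\label{eq:telescope}
\E(L_I-\chi_IL_{I-1})^2\le\frac1m .
\end{equation}
By Jensen's inequality and (P3), we also have $\E|L_i|\ge\E|L_m|\ge1-2\eps$ for every $i$.

Let $W_0:=(Z,I,X_{<I},Y_{>I})$. Let $\sigma_A$ be the sign of $L_I$ if $|L_I|\ge1/2$, and $0$ otherwise. Define $\sigma_B$ from $L_{I-1}$ in the same way. Then $\sigma_A$ is a function of $(W_0,X_I)$, and $\sigma_B$ is a function of $(W_0,Y_I)$. Set
\[
W:=(W_0,\sigma_A,\sigma_B),\qquad \sigma:=\sigma_A\sigma_B .
\]

For (a), fix $W_0$ and sum the formula in (P1) over $x_{>I}$ and $y_{<I}$. The two sums separate and leave $\kappa(x_I,y_I)$ times a function of $x_I$ times a function of $y_I$. Conditioning on $\sigma_A$ and $\sigma_B$ preserves this form.

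For (b), Markov's inequality applied to $1-|L_i|$ gives $\Pr[|L_i|<1/2]\le4\eps$. So $\Pr[\sigma=0]\le8\eps$. If $\sigma=-\chi_I$, then $L_I$ and $\chi_IL_{I-1}$ have opposite signs and differ by at least $1$. Now apply \eqref{eq:telescope}.

For (c), the expected divergence equals $\E\log\frac1{\mu(X_I\mid Y_I)}-H(X_I\mid W,Y_I)$. The variable $\sigma_B$ is determined by $(W_0,Y_I)$, and $\sigma_A$ takes three values. Therefore
\[
H(X_I\mid W,Y_I)\ \ge\ H(X_I\mid W_0,Y_I)-2
\ \ge\ \frac1m\sum_{i=1}^mH(X_i\mid Z,X_{<i},Y)-2
\ =\ \frac{H(X\mid Z,Y)}m-2 .
\]
The expected divergence is thus at most
\[
2+\frac1m\Bigl(\E\log\frac1{\prod_i\mu_i(X_i\mid Y_i)}-H(X\mid Z,Y)\Bigr).
\]
The expression in parentheses is the expected divergence between $P_Z$ and $\mu_1\times\dots\times\mu_m$ after both are conditioned on $Y$. By Fact~\ref{fact:chain} and (P2), it is at most $5mt\log K$. This proves the first bound. The second is symmetric, with the chain rule applied in the order $Y_m,\dots,Y_1$.
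\end{proof}

\subsubsection{Many Cycles Can Be Rewired}

Let $\omega=(x,y)$ be a completion of positive weight. For $c\in U(\omega)$, let $p_u(c)\to q_u(c)$ be the cut of type $u$ on the cycle $c$. For $g,h\in\Sym(U(\omega))$, let $\omega^{g,h}$ be the completion in which these cuts are replaced by
\[
p_1(c)\to q_1(gc),\qquad p_2(c)\to q_2(hc),\qquad p_3(c)\to q_3(g^{-1}c),\qquad p_4(c)\to q_4(h^{-1}c)
\]
for all $c\in U(\omega)$. Alice's new input $x^g$ does not depend on $h$, and Bob's new input $y^h$ does not depend on $g$. Distinct pairs $(g,h)$ give distinct completions. A permutation of a subset of $U(\omega)$ is extended by the identity.

The next claim rests on a classical fact about commutators. The \emph{support} of a permutation is the set of points it moves.

\begin{claim}\label{cl:comm}
If the supports of $g$ and $h$ are disjoint, then $\omega^{g,h}$ has the same values of $\kappa$, $\chi$ and $U$ as $\omega$. If the supports share exactly one point, then $\kappa(\omega^{g,h})=\kappa(\omega)/t^2$ and $\chi(\omega^{g,h})=-\chi(\omega)$.
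\end{claim}

\begin{proof}
In $\omega^{g,h}$, the lap starting at a mark $c\in U(\omega)$ passes four cuts and ends at the mark $h^{-1}g^{-1}hg(c)$. For disjoint supports this commutator is the identity. If the supports share only $c$, it maps $g^{-1}c\mapsto c\mapsto h^{-1}c\mapsto g^{-1}c$ and fixes every other point. Three cycles with one lap are then replaced by one cycle with three laps.
\end{proof}

Alice's two cuts split a useful cycle $c$ into an \emph{inner path}, from $q_1(c)$ to $p_3(c)$, and an \emph{outer path}, which contains the mark $c$. In $\omega^{g,1}$ the outer path of $c$ is paired with the inner path of $gc$. For a set $J$ of marks of type $1$, define
\[
O_J(\omega):=\{\omega^{g,1}: g\in\Sym(J\cap U(\omega))\}.
\]
This set consists of all pairings between the outer and inner paths of the cycles in $J\cap U(\omega)$. Its members have the same $y$, $\kappa$ and $U$. For fixed $J$, these sets therefore partition the completions of positive weight.

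Given $W$, call $c\in J\cap U(\omega)$ \emph{A-stuck for $(\omega,J)$} if more than half of the mass $Q(O_J(\omega))$ lies on the completions $\omega^{g,1}$ with $gc=c$. Define \emph{B-stuck} in the same way with Bob's moves $\omega^{1,h}$. For these moves the inner path of $c$ runs from $q_2(c)$ to $p_4(c)$.

Let $\bar J$ be the complement of $J$ among the marks of type $1$. Call $c\in U(\omega)$ \emph{free for $(\omega,J)$} if it is neither A-stuck for $(\omega,J\cup\{c\})$ nor B-stuck for $(\omega,\bar J\cup\{c\})$. From now on $J$ is a uniformly random set of marks of type $1$ of the block, independent of $\omega$ given $W$.

\begin{lemma}\label{lem:free}
The expected number of free cycles is at least $\gamma t/2$.
\end{lemma}

\begin{proof}
Fix $W$, $J$ and a part $O=O_J(\omega)$ of positive mass, and let $s:=|J\cap U(\omega)|$. We may assume $s\ge1$. The law $\mu(\cdot\mid O)$ is uniform on $s!$ completions. Let $\delta_O$ be the divergence of $Q(\cdot\mid O)$ from it.

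Under $Q(\cdot\mid O)$, let $G_c$ be the inner path paired with the outer path of $c$, and let $\eta_c$ be the probability that $c$ is A-stuck. Either $\eta_c=0$, or $\eta_c>1/2$ is the probability of a single value of $G_c$. In both cases $H(G_c)\le1+(1-\eta_c)\log s$. The variables $G_c$ determine the completion, and $s!\ge(s/e)^s$. Hence
\[
\delta_O\ \ge\ \log s!-\sum_cH(G_c)\ \ge\ \Bigl(\sum_c\eta_c\Bigr)\log s-3s .
\]
Treating the cases $s\le\sqrt t$ and $s>\sqrt t$ separately, we get
\[
\sum_c\eta_c\ \le\ \sqrt t+\frac{2(\delta_O+3N)}{\log t}.
\]
The parts $O$ refine the partition according to Bob's input. By Fact~\ref{fact:chain} and Lemma~\ref{lem:xor}(c), $\E\delta_O\le6t\log K$. Also $\E N\le t$ and $\log t\ge\beta\log K$. So the expected number of cycles that are A-stuck for $(\omega,J)$ is at most $\sqrt t+18t/\beta\le19t/\beta$.

For each mark $c$, the set $J\cup\{c\}$ has the law of $J$ conditioned on $c\in J$, an event of probability $1/2$. Thus the expected number of $c\in U(\omega)$ that are A-stuck for $(\omega,J\cup\{c\})$ is at most $38t/\beta$. The same bound holds for Bob. By (P4), the expected number of free cycles is at least $\gamma t-76t/\beta\ge\gamma t/2$.
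\end{proof}

\subsubsection{A Free Cycle Forces Errors}

\begin{lemma}\label{lem:switch}
Fix a value of $W$ with $\sigma\ne0$, a set $J$, and a mark $c$ of type $1$. Let $\mathcal F_c$ be the set of completions $\omega$ with $Q(\omega)>0$ and $\chi(\omega)=\sigma$ for which $c\in U(\omega)$ is free. Then
\[
Q(\mathcal F_c)\ \le\ t^2N^8\cdot Q(\chi=-\sigma).
\]
\end{lemma}

\begin{proof}
For a completion $\omega$ of positive weight with $c\in U(\omega)$, put
\[
U_A:=(J\cap U(\omega))\setminus\{c\},\qquad U_B:=(\bar J\cap U(\omega))\setminus\{c\}.
\]
Define its \emph{class} to be
\[
[\omega]:=\{\omega^{g,h}: g\in\Sym(U_A),\ h\in\Sym(U_B)\}.
\]
Here Alice re-pairs paths among the cycles in $U_A$, and Bob re-pairs paths among the cycles in $U_B$. The two operations act on disjoint vertex sets and preserve $U(\omega)$. So any two classes are equal or disjoint.

Choose a representative $\omega=(x,y)\in\mathcal F_c$ from each class that meets $\mathcal F_c$, and define
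\[
\mathcal M(\omega):=\{\omega^{g,h}: g\in\Sym(U_A\cup\{c\}),\ h\in\Sym(U_B\cup\{c\}),\ gc\ne c,\ hc\ne c\}.
\]
By Claim~\ref{cl:comm}, every member of $\mathcal M(\omega)$ has weight $\kappa(\omega)/t^2$ and $\chi=-\sigma$.

\emph{Step 1: the set $\mathcal M(\omega)$ has large mass.} Take $a,b$ from Lemma~\ref{lem:xor}(a). Let $A_0$ be the sum of $a(x^g)$ over the $g\in\Sym(U_A\cup\{c\})$ that fix $c$, and let $A_1$ be the sum over those that move $c$. Define $B_0$ and $B_1$ from $b(y^h)$ in the same way.

We have $Q(\omega^{g,1})=a(x^g)b(y)\kappa(\omega)$ with $b(y)\kappa(\omega)>0$. Since $c$ is not A-stuck for $(\omega,J\cup\{c\})$, it follows that $A_1\ge A_0$. Likewise $B_1\ge B_0$. Hence
\begin{equation}\label{eq:switch}
Q(\mathcal M(\omega))=\frac{\kappa(\omega)}{t^2}A_1B_1\ \ge\ \frac{\kappa(\omega)}{t^2}A_0B_0=\frac{Q([\omega])}{t^2}.
\end{equation}

\emph{Step 2: these sets overlap little.} Let $\omega'=\omega^{g,h}\in\mathcal M(\omega)$. Let $g_0$ be $g$ followed by the transposition of $c$ and $gc$, and define $h_0$ from $h$ in the same way. Both fix $c$, so $\omega^{g_0,h_0}\in[\omega]$.

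The permutations $g$ and $g_0$ differ at exactly two points, and so do their inverses. The same is true of $h$ and $h_0$. Thus $\omega^{g_0,h_0}$ arises from $\omega'$ by exchanging the heads of two cuts of each type. There are at most $N$ cuts of each type, so at most $N^8$ completions arise from a given $\omega'$ in this way. Since the classes are disjoint, $\omega'$ lies in $\mathcal M(\omega)$ for at most $N^8$ representatives. Summing \eqref{eq:switch} over the representatives proves the lemma.
\end{proof}

\subsubsection{The Main Contradiction}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Let $\mathcal G$ be the event that $\sigma=\chi(\omega)$ and $N\le t^2$. By Lemma~\ref{lem:xor}(b) and (P4), it fails with probability at most $8\eps+1/m+1/t\le9\eps$.

Let $N_{\mathrm{free}}\le N$ be the number of free cycles. Lemma~\ref{lem:free} and the Cauchy--Schwarz inequality give
\[
\E[N_{\mathrm{free}}\one_{\mathcal G}]\ \ge\ \frac{\gamma t}2-\sqrt{2t^2\cdot9\eps}\ \ge\ \frac{\gamma t}4\ \ge\ 1 .
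\]
On the other hand, apply Lemma~\ref{lem:switch} to each of the $N\le t^2$ marks of type $1$, and average over $W$ and $J$. By Lemma~\ref{lem:xor}(b) and \eqref{eq:params},
\[
\E[N_{\mathrm{free}}\one_{\mathcal G}]\ \le\ t^2\cdot t^2\cdot t^{16}\cdot\Pr[\sigma=-\chi(\omega)]\ \le\ \frac{t^{20}}m\ <\ 1 .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Take the majority of a constant number of independent runs to reduce the error to $\eps$. The new program has time $O(T)$ and space $S'=S+O(1)$. Define the parameters of this section with $S'$ in place of $S$.

Suppose first that $K$ is large enough. By averaging, some deterministic program with these bounds has error at most $\eps$ under $\Ew(n,\theta)$. By Theorems~\ref{thm:sim} and~\ref{thm:game}, its time exceeds $kn=\Omega(n\log(2n/S))$.

Otherwise $n/S$ is bounded by an absolute constant, and it suffices to show $T=\Omega(n)$. Choose $\lfloor n/3\rfloor$ disjoint triples. Changing the identity permutation into a $3$-cycle on any one triple changes $f$. So on the identity the program must query each triple with probability at least $1/3$, and $T\ge\lfloor n/3\rfloor/3$.
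\end{proof}

\begin{thebibliography}{BBCR10}
\small
\bibitem[Abr91]{Abr91} K.~Abrahamson. Time-space tradeoffs for algebraic problems on general sequential machines. \emph{J. Comput. Syst. Sci.} 43, 1991.
\bibitem[AHK+26]{AHK26} B.~Aryanfard, M.~Henzinger, J.~Kuszmaul, J.~Nogler and V.~Vassilevska Williams. Connectivity in a new bounded-space dynamic model. arXiv:2611.08351, 2026.
\bibitem[Ajt02]{Ajt02} M.~Ajtai. Determinism versus nondeterminism for linear time RAMs with memory restrictions. \emph{J. Comput. Syst. Sci.} 65, 2002.
\bibitem[Ajt05]{Ajt05} M.~Ajtai. A non-linear time lower bound for Boolean branching programs. \emph{Theory of Computing} 1, 2005.
\bibitem[AM88]{AM88} N.~Alon and W.~Maass. Meanders and their applications in lower bounds arguments. \emph{J. Comput. Syst. Sci.} 37, 1988.
\bibitem[AS23]{AS23} S.~Assadi and J.~Sundaresan. (Noisy) gap cycle counting strikes back: random order streaming lower bounds for connected components and beyond. arXiv:2305.11053, 2023.
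\bibitem[BBCR10]{BBCR10} B.~Barak, M.~Braverman, X.~Chen and A.~Rao. How to compress interactive communication. \emph{STOC}, 2010.
\bibitem[BC82]{BC82} A.~Borodin and S.~Cook. A time-space tradeoff for sorting on a general sequential model of computation. \emph{SIAM J. Comput.} 11, 1982.
\bibitem[BCM13]{BCM13} P.~Beame, R.~Clifford and W.~Machmouchi. Element distinctness, frequency moments, and sliding windows. \emph{FOCS}, 2013.
\bibitem[Bea91]{Bea91} P.~Beame. A general sequential time-space tradeoff for finding unique elements. \emph{SIAM J. Comput.} 20, 1991.
\bibitem[BJKS04]{BJKS04} Z.~Bar-Yossef, T.~S.~Jayram, R.~Kumar and D.~Sivakumar. An information statistics approach to data stream and communication complexity. \emph{J. Comput. Syst. Sci.} 68, 2004.
\bibitem[BJS01]{BJS01} P.~Beame, T.~S.~Jayram and M.~Saks. Time-space tradeoffs for branching programs. \emph{J. Comput. Syst. Sci.} 63, 2001.
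\bibitem[BLP15]{BLP15} P.~Beame, V.~Liew and M.~P\u{a}tra\c{s}cu. Finding the median (obliviously) with bounded space. \emph{ICALP}, 2015. arXiv:1505.00090.
\bibitem[BRS93]{BRS93} A.~Borodin, A.~Razborov and R.~Smolensky. On lower bounds for read-$k$-times branching programs. \emph{Computational Complexity} 3, 1993.
\bibitem[BSSV03]{BSSV03} P.~Beame, M.~Saks, X.~Sun and E.~Vee. Time-space trade-off lower bounds for randomized computation of decision problems. \emph{J. ACM} 50, 2003.
\bibitem[BV02]{BV02} P.~Beame and E.~Vee. Time-space tradeoffs, multiparty communication complexity, and nearest-neighbor problems. \emph{STOC}, 2002.
\bibitem[Cha10]{Cha10} T.~M.~Chan. Comparison-based time-space lower bounds for selection. \emph{ACM Trans. Algorithms} 6, 2010.
\bibitem[DGP21]{DGP21} B.~Dudek, P.~Gawrychowski and K.~Pokorski. Strictly in-place algorithms for permuting and inverting permutations. arXiv:2101.03978, 2021.
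\bibitem[Ewe72]{Ewe72} W.~J.~Ewens. The sampling theory of selectively neutral alleles. \emph{Theoretical Population Biology} 3, 1972.
\bibitem[FMP95]{FMP95} F.~E.~Fich, J.~I.~Munro and P.~V.~Poblete. Permuting in place. \emph{SIAM J. Comput.} 24, 1995.
\bibitem[GV19]{GV19} W.~T.~Gowers and E.~Viola. Interleaved group products. \emph{SIAM J. Comput.} 48, 2019.
\bibitem[JRSW99]{JRSW99} S.~Jukna, A.~Razborov, P.~Savick\'y and I.~Wegener. On P versus NP\,$\cap$\,co-NP for decision trees and read-once branching programs. \emph{Computational Complexity} 8, 1999.
\bibitem[Knu71]{Knu71} D.~E.~Knuth. Mathematical analysis of algorithms. \emph{IFIP Congress}, 1971.
\bibitem[Ko26]{Ko26} Y.~K.~Ko. An $\Omega((\log n/\log\log n)^2)$ cell-probe lower bound for dynamic Boolean data structures. \emph{FOCS}, 2026.
\bibitem[PR98]{PR98} J.~Pagter and T.~Rauhe. Optimal time-space trade-offs for sorting. \emph{FOCS}, 1998.
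\bibitem[RS95]{RS95} R.~Raz and B.~Spieker. On the ``log rank''-conjecture in communication complexity. \emph{Combinatorica} 15, 1995.
\bibitem[She26]{She26} A.~A.~Sherstov. Optimal XOR lemmas for information complexity. arXiv:2611.30432, 2026.
\bibitem[SY25]{SY25} P.~Sawettamalya and H.~Yu. Strong XOR lemma for information complexity. \emph{STOC}, 2025. arXiv:2411.13015.
\bibitem[VY11]{VY11} E.~Verbin and W.~Yu. The streaming complexity of cycle counting, sorting by reversals, and other problems. \emph{SODA}, 2011.
\bibitem[Yu22]{Yu22} H.~Yu. Strong XOR lemma for communication with bounded rounds. \emph{FOCS}, 2022.
\end{thebibliography}

\appendix

\section{Omitted Proofs}\label{app:omitted}

\begin{proof}[Proof of Fact~\ref{fact:ewens}]
Extensions of the given arcs correspond bijectively to permutations of the $M$ paths. The number of cycles of an extension is the number of cycles already closed plus the number of cycles of the induced permutation. This proves (a).

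For (b), the permutations containing the given cycles have total weight $\theta^s\prod_{j=0}^{M-\nu-1}(\theta+j)$. Divide by $\prod_{j=0}^{M-1}(\theta+j)$.

For (c), there are $n(n-1)\cdots(n-l+1)/l$ possible cycles of length $l$. By (b), the expected number that occur is
\[
\frac\theta l\prod_{j=1}^l\frac{n-j+1}{\theta+n-j}.
\]
Each factor of the product is at most $1$. For $l\le n/2$ each is at least $(1+2\theta/n)^{-1}$, so the product is at least $e^{-2\theta l/n}$. For ordered pairs with $l+l'\le n$, the same count gives $\theta^2/(ll')$ times a product of $l+l'$ such factors.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:unread}]
Let $R(e)$ be the set of windows that read the arc $e$. Since $\sum_e|R(e)|\le kn$, the set $\mathcal E$ of arcs with $|R(e)|\le2k$ has size at least $n/2$. Consider
\[
\Sigma:=\sum_{e\in\mathcal E}2^{|R(e)|}\,\one[\text{all windows in $R(e)$ are Alice's}].
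\]
Each term has mean $1$. Two terms are independent if their sets of windows are disjoint. Otherwise their covariance is at most $2^{|R(e)\cap R(e')|}\le4^k$. An arc in $\mathcal E$ shares a window with at most $2kw$ arcs. Hence $\operatorname{Var}\Sigma\le2kw4^k|\mathcal E|$, and Chebyshev's inequality gives
\[
\Pr\bigl[\Sigma<|\mathcal E|/2\bigr]\ \le\ \frac{16kw4^k}n\ \le\ \frac{16k4^k}{K^2}\ \le\ \frac1{4K}.
\]
Each term is at most $4^k$. So when $\Sigma\ge n/4$, Bob leaves at least $n/4^{k+1}$ arcs unread. The same argument applies with the players exchanged.
\end{proof}

\section{Upper Bounds}\label{app:upper}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
We truncate the two-directional search of~\cite{FMP95} at radius $R:=\lceil(6n/S)^2\rceil$. For each $v\in[n]$ in turn, compute $\pi^d(v)$ and $\pi^{-d}(v)$ for $d=1,\dots,R$. Stop if either is smaller than $v$. If $\pi^d(v)=v$, stop and increase a counter. If the search survives all $R$ steps, store $v$.

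The counter now equals the number of cycles of length at most $R$. Every longer cycle contains a stored vertex, namely its minimum, and no other cycle contains one. While a stored vertex remains, walk once around its cycle, delete the stored vertices on it, and increase the counter. The final count is $\cyc(\pi)$.

A vertex that survives $d$ steps lies on a cycle longer than $d$ and is smaller than every other vertex within distance $d$. For such vertices the sets $\{v,\pi(v),\dots,\pi^d(v)\}$ are disjoint, so there are at most $n/(d+1)$ of them. The total number of queries is therefore at most
\[
2\sum_{d=0}^{R-1}\frac n{d+1}+n=O\bigl(n\log(2n/S)\bigr).
\]
The state consists of $O(\log n)$ bits, including a step counter, and a subset of $[n]$ of size at most $n/R$. Such a subset can be described with $(n/R)\log(eR)\le3n/\sqrt R\le S/2$ bits. The space is at most $S$ when $C_0$ is large enough.
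\end{proof}

\paragraph{Without Inverse Queries}
A randomized program can compare vertices in a uniformly random order and search only forward. Each vertex then survives $d$ steps with probability at most $1/(d+1)$, so the bounds on the number of queries and of stored vertices hold in expectation. Increase $R$ by a constant factor, and abort if either quantity exceeds six times its bound. By Markov's inequality the error is at most $1/3$.

\begin{proof}[Proof of Corollary~\ref{cor:sep}]
Let $F(x)=1$ if $x\in[n]^n$ is a permutation with $f(x)=-1$, and let $F(x)=0$ otherwise. Checking distinctness and counting the vertices that are least on their cycles computes $F$ in logarithmic space. The lower bounds follow from Theorem~\ref{thm:main}(a).

A nondeterministic program guesses vertices $v_1<v_2<\cdots$ one at a time. It follows $x$ from $v_j$ until the first return to $v_j$, and rejects if it meets a smaller vertex. It also rejects unless the walks have total length exactly $n$, and it never makes more than $n$ queries.

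If the program does not reject, the walks are cycles with distinct minima that cover $[n]$. Then $x$ is a permutation and the number of walks is $\cyc(x)$. Every permutation has such a run, and the program remembers only $O(\log n)$ bits. This gives the program for $F$. The program for $1-F$ accepts the other residues of the count, and may instead guess two positions with equal values.
\end{proof}

\end{document}
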